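# The sparse multiple problem for univariate polynomials is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large fixed $t$, no algorithm decides whether a polynomial $f\in\mathbb Z[x]$ divides a nonzero polynomial with at most $t$ terms. Hence sparsest multiples are not computable. This answers a question of Giesbrecht, Roche and Tilak. Undecidability was previously known only for non-principal ideals in many variables. We also show that the problem is decidable when $f$ has degree $d\ge5$ and Galois group $S_d$, and $t\le\lceil d/2\rceil$. This second result uses the conjugation argument from Bacik's solution of the order-4 Skolem Problem, and its quantitative form drives the reduction to one variable.

## 1. Introduction

For a positive integer $t$, consider the following problem.

> **SM($t$).** Given $f\in\mathbb Q[x]$, decide whether $f$ divides a nonzero polynomial with at most $t$ terms.

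### Previous results

The arithmetic study of sparse multiples goes back to Posner and Rumsey [PR] and Győry and Schinzel [GS]. The best algorithmic results are as follows.

- Giesbrecht, Roche and Tilak [GRT] solved SM(2). For fixed $t\ge3$, their algorithm needs an a priori bound on the height of the multiple, and it excludes polynomials having both repeated cyclotomic and non-cyclotomic factors. They posed the removal of these restrictions as an open problem [GRT, §6].
- Bilu and Luca [BL] effectively bounded the trinomials with given algebraic roots, apart from the obvious infinite families. This decides SM(3) for squarefree $f$; see [BHK].
- Boege, Hofer and Kahle [BHK] proved in 2026 that it is undecidable whether an ideal of $\mathbb Q[x_1,\dots,x_N]$ contains a trinomial. Their ideals are zero-dimensional and non-principal, and the Diophantine unknowns are stored in the exponents of separate variables. Their result does not cover principal ideals, so it leaves SM($t$) open.

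### New results

**Theorem 1.** *There is a constant $t_0$ such that SM($t$) is undecidable for every fixed $t\ge t_0$. More precisely, it is many-one complete for recursively enumerable sets, even for inputs*
$$f=(x^M-1)^m g,$$
*where $m$ is an absolute constant and $g\in\mathbb Z[x]$ is irreducible over $\mathbb Q$ with full symmetric Galois group.*

Thus the least number of terms in a nonzero multiple of $f$ is not computable. There is also no computable bound for the least degree of a $t$-term multiple when one exists, since such a bound would reduce SM($t$) to linear algebra. In particular, the two restrictions in [GRT] cannot both be removed.

Let $g(0)\ne0$. Call a finite set $S\subset\mathbb Z$ a *circuit of $g$* if the monomials $x^n$, $n\in S$, are minimally linearly dependent modulo $g$. Then $g$ has a nonzero multiple with at most $t$ terms exactly when it has a circuit of size at most $t$.

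**Theorem 2.** *Let $g\in\mathbb Q[x]$ be irreducible of degree $d\ge5$ with Galois group $S_d$, and let $t\le\lceil d/2\rceil$. Up to translation, $g$ has finitely many circuits of size at most $t$, and they can be computed. In particular, SM($t$) is decidable for such $g$.*

### Method and credit

Bacik [B] observes that a tie $|\lambda|=|\mu|$ between complex roots is an algebraic identity $\lambda\bar\lambda=\mu\bar\mu$. The identity can be tested at every other absolute value, and Kronecker's theorem then limits which ties can occur. We use this argument to obtain many roots of distinct moduli. Generalized Vandermonde determinants in these roots have dominant terms, and this bounds the diameters of circuits (§2).

The bound is polynomial in the logarithmic height. A counting argument therefore produces rational polynomials whose sparse multiples all have sparse cofactors (§3). This lets one variable simulate many (§5). Separately, §4 encodes Diophantine equations in multivariate principal ideals.

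Several other ideas are borrowed. Arguments about conjugates of equal modulus go back at least to Smyth [S]. Splitting at large gaps is familiar from Lenstra [L], although our bound must not depend on the coefficients of the multiple. Our specialization step is in the spirit of [AMZ], and our Wronskian estimate follows [BM, V]. Encoding arithmetic by monomials modulo a power of $y-1$ appears in Dong [D], and [BHK] uses a related device.

### Conventions

We work with Laurent polynomials, which does not affect SM($t$) when $f(0)\ne0$. We write $\operatorname{wt}(F)$ for the number of terms of $F$. The weight of a vector is the sum of the weights of its entries.

We use Hajós's lemma: *a nonzero multiple of $(y-1)^m$ has at least $m+1$ terms.* Indeed, if $\sum c_jy^{n_j}$ is such a multiple, then $\sum c_jn_j^i=0$ for $0\le i<m$, which is a Vandermonde system.

Each circuit of $g$ supports a multiple of $g$, unique up to a scalar, which we call a *circuit polynomial*. By linear algebra, a multiple with at most $t$ terms is a linear combination of at most $t$ circuit polynomials supported within its support.

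## 2. Ties and gaps

**Lemma 3.** *Let $g$ be irreducible of degree $d\ge5$ with Galois group $S_d$. Two roots of $g$ with the same modulus are equal or complex conjugate.*

*Proof.* Suppose that all roots had equal absolute values at every place of the splitting field. By Kronecker's theorem, their ratios would be roots of unity. For some $N$, all roots would then have the same $N$th power, which would be rational. The Galois group would be solvable, which is false.

Hence there is a place $v$ at which the absolute values $b_1\ge\dots\ge b_d$ of the roots satisfy $b_1>b_d$. Order the roots accordingly.

Suppose $\lambda\bar\lambda=\mu\bar\mu$ with $\mu\notin\{\lambda,\bar\lambda\}$. Choose an automorphism $\sigma$ taking $\{\lambda,\bar\lambda\}$ to the first one or two roots, and $\{\mu,\bar\mu\}$ to the last one or two. Then
$$|\sigma(\lambda\bar\lambda)|_v\ge b_1b_2>b_{d-1}b_d\ge|\sigma(\mu\bar\mu)|_v,$$
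a contradiction. ∎

**Lemma 4.** *Let $g$ be as in Lemma 3, and let $h$ be the absolute logarithmic height of its roots. Suppose that roots $\lambda_1,\dots,\lambda_t$ satisfy $\log|\lambda_{i+1}|-\log|\lambda_i|\ge\eta$, where $0<\eta\le1$. Then every circuit of size at most $t$ has diameter at most $t\Theta^t$, where*
$$\Theta=c(d)(1+h)/\eta$$
*and $c(d)\ge2$ is computable.*

*Proof.* Let $n_1<\dots<n_s$ be a circuit with $s\le t$. Then $\det(\lambda_i^{n_j})_{i,j\le s}=0$.

Let $\Delta\ge1$, and suppose that some gap $n_{j+1}-n_j$ exceeds $\Delta$. Let $\Gamma$ be the smallest such gap. Cut the circuit at all gaps exceeding $\Delta$, obtaining consecutive blocks $S_1,\dots,S_k$. Put $N_b=\min S_b$. Laplace expansion gives
$$0=\sum_I\pm A(I)\prod_b\prod_{i\in I_b}\lambda_i^{N_b},\qquad A(I)=\prod_b\det(\lambda_i^{n-N_b})_{i\in I_b,\ n\in S_b}.\tag{1}$$
Here $I=(I_1,\dots,I_k)$ runs over the ordered partitions of $\{1,\dots,s\}$ with $|I_b|=|S_b|$.

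Each $S_b$ is a proper subset of a circuit. So the matrix $(\lambda^n)$, with rows indexed by all $d$ roots and columns by $n\in S_b$, has a nonzero maximal minor. The Galois group permutes its maximal minors transitively, up to sign. Hence every $A(I)$ is nonzero.

The number $A(I)$ has degree at most $d!$ and height $O_d(\Delta(1+h))$. Liouville's inequality gives
$$\bigl|\log|A(I)|\bigr|=O_d(\Delta(1+h)),$$
with computable constants.

The logarithm of the modulus of the double product in (1) is
$$N_1\sum_{i\le s}\log|\lambda_i|+\sum_{b\ge2}(N_b-N_{b-1})\sum_{i\in I_b\cup\dots\cup I_k}\log|\lambda_i|.$$
The increasing partition maximizes every inner sum, and any other partition loses at least $\eta$ in one of them. Also $N_b-N_{b-1}\ge\Gamma$. The vanishing of (1) therefore forces
$$\eta\Gamma\le\log s!+O_d(\Delta(1+h)).$$
Thus $\Gamma\le\Theta\Delta$ for a suitable $c(d)$.

If some gap exceeded $\Theta^t$, each of the $t$ intervals $(\Theta^i,\Theta^{i+1}]$, $0\le i<t$, would contain a gap. But there are fewer than $t$ gaps. ∎

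*Proof of Theorem 2.* By Lemma 3, there are $t$ roots of distinct moduli. Compute a valid $\eta$ and an upper bound for $h$. Lemma 4 leaves finitely many sets to test by linear algebra. ∎

## 3. Forcing sparse cofactors

In this section, fix $t$ and a polynomial
$$C\in 6+2x^2+6x\,\mathbb Z[x].\tag{2}$$
Put $e=\deg C\ge2$. For $d>e$, write $g_\tau=\tau x^d+C$.

**Proposition 5.** *From $t$ and $C$ one can compute $d_0$ with the following property. For every prime $d>d_0$ with $d\equiv1\pmod3$, one can compute $\tau\in\mathbb Q^\times$ such that $g_\tau$ has Galois group $S_d$ and, for all $G\in\mathbb Q[x^{\pm1}]$,*
$$\operatorname{wt}(g_\tau G)\le t\quad\Longrightarrow\quad\operatorname{wt}(G)\le t^4\operatorname{wt}(C)^{t^2}.$$

We first replace $\tau$ by an indeterminate $z$. For $\zeta\in\overline{\mathbb Q}^{\times}$, the polynomial $zx^d+\zeta C$ is irreducible in $\overline{\mathbb Q}(z)[x]$, because it is linear in $z$ with coprime coefficients. Put $I=-zx^d/C$, so that $I\equiv1\pmod{g_z}$.

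**Lemma 6.** *Suppose that $d$ exceeds a suitable computable function of $s,b,e$. Let $p_1,\dots,p_s\in\mathbb Q(z)[x]$ have degree at most $b$ in $x$, and let $n_1,\dots,n_s\in\mathbb Z$. If $g_z$ divides $\sum p_jx^{n_j}$, then there are integers $q_j$ such that*
$$\sum_jp_jx^{n_j}I^{-q_j}=0\quad\text{in }\mathbb Q(z,x).$$

*Proof.* We use induction on $s$, the case $s=0$ being trivial. We may assume that all $p_j$ are nonzero. Consider the derivation
$$\mathcal D=Cx\,\partial_x+(xC'-dC)z\,\partial_z.$$
It multiplies both $zx^d$ and $C$ by $xC'$. Hence it preserves the ideal $(g_z)$ and kills $I$. Since $\mathbb Q(z,x)=\mathbb Q(I,x)$ and $\mathcal Dx\ne0$, its kernel is $\mathbb Q(I)$.

We claim that there are $i\ne j$ and nonzero $A,B\in\mathbb Q(z)[x]$, of degree at most $2^s(b+e)$, such that
$$Ax^{n_j}/(Bx^{n_i})\in\mathbb Q(I).\tag{3}$$
Put $F_j=p_jx^{n_j}$ and $F=\sum F_j$. Then $g_z$ divides
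$$x^{-n_1}(F_1\mathcal DF-F\mathcal DF_1)=\sum_{j\ge2}x^{-n_1}(F_1\mathcal DF_j-F_j\mathcal DF_1).$$
The $j$th summand is $x^{n_j}$ times a polynomial of degree at most $2b+e$. If a summand vanishes, we obtain (3). Otherwise we repeat the procedure with this shorter relation. For large $d$ we cannot reach a relation with a single nonzero summand, because its coefficient would have degree less than $d$. This proves the claim.

Write (3) as $\Psi(I)$. A zero or pole $\zeta\in\overline{\mathbb Q}^{\times}$ of $\Psi$ would force $zx^d+\zeta C$ to divide $A$ or $B$. This is impossible by degree, so $\Psi(I)=\gamma I^q$ with $\gamma\in\mathbb Q^\times$ and $q\in\mathbb Z$.

Relabel so that $i=1$ and $j=2$. Then
$$A\Bigl(p_1x^{n_1}+p_2x^{n_2}I^{-q}+\sum_{j\ge3}p_jx^{n_j}\Bigr)=(Ap_1+\gamma Bp_2)x^{n_1}+\sum_{j\ge3}Ap_jx^{n_j}.$$
The right side is divisible by $g_z$, since $I\equiv1$. It has $s-1$ summands, with coefficients of degree at most $b+2^s(b+e)$. Apply the induction hypothesis and divide by $A$. ∎

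*Proof of Proposition 5.* Take $d_0\ge\max(5,2t,e)$ large enough for Lemma 6 with $s\le t$ and $b=0$.

**Step 1: the Galois group.** Let $\tau\in\mathbb Q$ be a unit at 2 and at 3. Then $g_\tau$ is Eisenstein at 2. Modulo 3 it equals $x^2(\tau x^{d-2}+2)$, and the second factor is separable.

By Hensel's lemma, $g_\tau$ factors over $\mathbb Q_3$ into an Eisenstein quadratic and a polynomial with unramified splitting field. So inertia at 3 contains a transposition. A transitive group of prime degree $d$ containing a transposition is $S_d$.

**Step 2: choosing $\tau$.** Call such a $\tau$ *good* if, for every circuit $S$ of $g_\tau$ of size at most $t$, the monomials $x^n$, $n\in S$, are also dependent over $\mathbb Q(z)$ modulo $g_z$. Goodness is decidable by Theorem 2. We show that some
$$\tau_l=\frac{6l+7}{6l+1}$$
is good, so that a search will find one.

By Lemma 3, $x^d+C$ has $t$ roots of distinct moduli. Since $\tau_l\to1$, Lemma 4 applies to $g_{\tau_l}$ with one fixed $\eta$ for all large $l$. For $T\le l<2T$, the roots have height $O(\log T)$. Thus all circuits of size at most $t$ have diameter at most some integer $Y=O((\log T)^t)$.

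There are at most $(Y+1)^t$ nonempty subsets of $\{0,\dots,Y\}$ of size at most $t$. Consider one whose monomials are independent modulo $g_z$. The coefficients of their remainders are polynomials in $1/z$ of degree at most $Y$. A nonzero maximal minor of this coefficient matrix has at most $tY$ zeros. So the set becomes dependent for at most $tY$ values of $\tau$.

Hence at most $t(Y+1)^{t+1}$ of the $T$ values $\tau_l$ are not good. This is less than $T$ for large $T$.

**Step 3: cofactors.** Fix a good $\tau$ and a circuit $\{n_1,\dots,n_s\}$ of $g_\tau$ with $s\le t$. Lemma 6 gives integers $q_j$ such that the functions
$$\phi_j=x^{n_j-dq_j}(-C)^{q_j}\in\mathbb Q(x)$$
are dependent over $\mathbb Q(z)$, and hence over $\mathbb Q$. Shift the $q_j$ so that $\min q_j=0$.

We have $\phi_j\equiv\tau^{q_j}x^{n_j}\pmod{g_\tau}$, so every proper subfamily of the $\phi_j$ is independent. Thus $\sum\gamma_j\phi_j=0$ with all $\gamma_j\in\mathbb Q^\times$.

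Let $W_j$ be the Wronskian of the $\phi_i$, $i\ne j$, with respect to $\theta=x\,d/dx$. The $W_j$ are nonzero constant multiples of one another. Each $C^l\theta^l\phi_i/\phi_i$ is a polynomial of degree at most $le$. Therefore, with $a=\binom{s-1}2$,
$$W_j=A_jC^{-a}\prod_{i\ne j}\phi_i,\qquad 0\ne A_j\in\mathbb Q[x],\quad\deg A_j\le ae.$$
So $A_i\phi_j$ is a nonzero constant multiple of $A_j\phi_i$. Choose $j$ with $q_j=0$. Since $C(0)\ne0$, we get $C^{q_i}\mid A_i$, and hence $q_i\le a\le t^2$.

The circuit polynomial is
$$\sum_j\gamma_j\tau^{q_j}x^{n_j}=\sum_j\gamma_jx^{n_j-dq_j}\bigl((\tau x^d)^{q_j}-(-C)^{q_j}\bigr).$$
Dividing each bracket by $g_\tau=\tau x^d-(-C)$ shows that the cofactor has at most $t^3\operatorname{wt}(C)^{t^2}$ terms. Every multiple of weight at most $t$ is a combination of at most $t$ such circuit polynomials. ∎

## 4. Encoding an equation in a principal ideal

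Fix integers $r\ge1$ and $m\ge2^{r+1}$, and put
$$k=2^{r+1}-1,\qquad\varpi=(y-1)^m.$$
Let $D\in\mathbb Z[\xi_1,\dots,\xi_r]$ have degree less than $m$ in each variable. Call $D$ *solvable* if it has a zero in $\mathbb Z^r$.

**Proposition 7.** *There is $t_0=t_0(r,m)$ with the following property. From $D$ and $t\ge t_0$ one can compute a polynomial*
$$P=X_n+6+2X_1+6P_1,$$
*where $P_1\in\mathbb Z[y,X_2,\dots,X_{n-1}]$ has no constant term, such that:*

*(a) If $D$ is solvable, then $\operatorname{wt}(PG)\le t$ for some nonzero Laurent polynomial $G$ divisible by $\varpi$, in which every exponent of every $X_i$ is 0 or 1.*

*(b) Otherwise, $\operatorname{wt}(PG)>t$ for every nonzero Laurent polynomial $G$ in $y,X_1,\dots,X_n$ divisible by $\varpi$.*

### 4.1. A system of congruences

Let $\mathcal W$ be the set of words of length at most $r$ over $\{0,\dots,m-1\}$. Expand
$$D=\sum_{|\alpha|=r}D_\alpha\prod_{i=1}^r\binom{\xi_i}{\alpha_i}.$$
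For a family $H=(H_\alpha)_{\alpha\in\mathcal W}$ in $\mathbb Q[y^{\pm1}]$, consider the congruences
$$H_\alpha-\sum_{i=0}^{m-1}(y-1)^iH_{\alpha i}\equiv0\pmod\varpi\qquad(|\alpha|<r),\tag{4}$$
$$\sum_{|\alpha|=r}D_\alpha H_\alpha\equiv0\pmod\varpi.\tag{5}$$
Here $\alpha i$ is the word $\alpha$ followed by the letter $i$. *Level $j$* consists of the $H_\alpha$ with $|\alpha|=j$. Let $s_j$ be the number of distinct exponents occurring at level $j$.

**Lemma 8.** *If $D$ is solvable, then (4) and (5) have a solution with all $s_j=1$. Conversely, if they have a nonzero solution with $\sum_{j=0}^r2^js_j\le k$, then $D$ is solvable.*

*Proof.* For every $\xi\in\mathbb Z$,
$$y^\xi\equiv\sum_{i<m}\binom\xi i(y-1)^i\pmod\varpi.\tag{6}$$
If $D(\xi_1,\dots,\xi_r)=0$, a solution is therefore given by
$$H_\alpha=y^{-\xi_1-\dots-\xi_j}\prod_{i\le j}\binom{\xi_i}{\alpha_i}\qquad(|\alpha|=j).$$

Conversely, let $H\ne0$ be a solution with $\sum2^js_j\le k$. If level $j+1$ vanishes, each entry of level $j$ is a multiple of $\varpi$ with at most $k<m$ terms, so it vanishes too. Thus the nonzero levels are $j_0,\dots,r$ for some $j_0$. Since
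$$k-\sum_{j=j_0}^r2^j=2^{j_0}-1,$$
each of them has $s_j=1$. On these levels write $H_\alpha=h_\alpha y^{n_j}$ with $h_\alpha\in\mathbb Q$.

If $j_0>0$, then (4) at level $j_0-1$ forces level $j_0$ to vanish. Hence $j_0=0$ and $h_\emptyset\ne0$.

Put $\xi_j=n_{j-1}-n_j$. By (4) and (6), $h_{\alpha i}=h_\alpha\binom{\xi_j}i$ whenever $|\alpha|=j-1$. Now (5) says that $h_\emptyset D(\xi_1,\dots,\xi_r)=0$. ∎

### 4.2. Turning the cost into a number of terms

Put $c=m^{r+1}+5m^4$ and $E=(k+3)c$. List the entries of level $j$ as $H_{j,0},H_{j,1},\dots$, and define
$$L_{j,e}=\sum_ie^iH_{j,i}\qquad(E\le e<2E).$$

**Lemma 9.** *For every family $H$ of Laurent polynomials and every $j$, all but at most $c$ values of $e$ satisfy*
$$\operatorname{wt}\bigl((y^e-1)^mL_{j,e}\bigr)\ge(m+1)\min(s_j,m).$$

*Proof.* Let $S$ be the set of exponents at level $j$, and let $s=\min(s_j,m)$. We may assume $s\ge1$. If some $E$ consecutive integers contain $s$ elements of $S$, choose those elements. Otherwise choose any $s$ elements of $S$.

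The coefficient of a chosen exponent in $L_{j,e}$ is a nonzero polynomial in $e$ of degree less than $m^r$. After discarding at most $m^{r+1}$ values of $e$, all chosen exponents occur in $L_{j,e}$.

In the first case, the chosen exponents are distinct modulo $e$. Each of their residue classes contributes a nonzero multiple of $\varpi$ to the product, and hence at least $m+1$ terms.

In the second case, each chosen $n$ has at most $(4m+1)m\le5m^2$ other elements $n'\in S$ within distance $2mE$. Discard the values $e=|n-n'|/l$ for these pairs and $1\le l\le m$. There are at most $5m^4$ of them. For each remaining $e$, the $m+1$ terms arising from a chosen exponent meet no terms arising from other exponents. ∎

Define a $\mathbb Q(y)$-linear map $\mathcal L$ on $\mathbb Q(y)^{\mathcal W}$. Its coordinates are the left sides of (4) and (5), together with $2^j$ copies of $(y^e-1)^mL_{j,e}$ for every $j$ and $e$. Its matrix entries are polynomials of degree at most $2mE$. Put
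$$\kappa_1=(m+1)(kE+c).$$

**Lemma 10.** *If $D$ is solvable, there is a family $H$, each of whose entries has at most one term, such that $\mathcal L(H)$ is nonzero, is divisible by $\varpi$, and has weight at most $\kappa_1$. Otherwise, every nonzero vector in $\operatorname{im}\mathcal L$ with entries in $\varpi\mathbb Q[y^{\pm1}]$ has weight greater than $\kappa_1$.*

*Proof.* In the solvable case, take the solution constructed in Lemma 8. Coordinate (5) is zero. There are at most $c$ coordinates (4), each of weight at most $m+1$. The remaining coordinates have total weight at most $(m+1)kE$, and those from level 0 are nonzero.

Now suppose that $D$ is not solvable and that $\mathcal L(H)\ne0$ has entries in $\varpi\mathbb Q[y^{\pm1}]$. Put $\psi_e=(y^e-1)/(y-1)$. Each $\psi_e^mL_{j,e}$ is a Laurent polynomial, and consecutive $\psi_e$ have no common zero. So at any point of $\mathbb C^\times$, the function $L_{j,e}$ is regular for at least $\lfloor E/2\rfloor\ge m^r$ values of $e$. Inverting a Vandermonde matrix shows that every $H_\alpha$ is regular there.

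Thus $H$ is a nonzero Laurent polynomial solution of (4) and (5). Lemma 8 gives $\sum2^js_j\ge k+1$. Since $m\ge k+1$, also $\sum2^j\min(s_j,m)\ge k+1$. Lemma 9 now gives
$$\operatorname{wt}\mathcal L(H)\ge(m+1)(E-c)(k+1)=(m+1)(kE+2c)>\kappa_1.\qquad∎$$

### 4.3. A replication lemma

Let $K$ be a field of characteristic zero, and let $\Lambda\subseteq K^A$ be a subspace. Take $R$ groups of variables $u_\rho=(u_{\rho1},\dots,u_{\rho A})$. For nonempty $S\subseteq[R]=\{1,\dots,R\}$ and $v\in K^A$, put
$$\ell_S(v)=\sum_{\rho\in S}\sum_av_au_{\rho a}.$$
Let $I_S$ be the ideal generated by the $\ell_S(v)$, $v\in\Lambda$, in the Laurent ring over $K$ in the groups indexed by $S$.

**Lemma 11.** *Let $\kappa$ be a positive integer and let $R\ge8\kappa$. Suppose that $0\ne F\in I_{[R]}$ has at most $\kappa R$ terms. Then there are a nonzero $v\in\Lambda$, a monomial $\mu$, and a set $S$ with $|S|\ge R-4\kappa$, such that every term of $\mu\,\ell_S(v)$ is a term of $F$, with the same coefficient.*

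*Proof.* Let $V_S$ be the linear space defined by $\sum_{\rho\in S}u_\rho\in\Lambda^\perp$. If $|S|\ge2$, it contains a point with all coordinates nonzero. In that case $I_S$ is proper, and every polynomial in $I_S$ vanishes on $V_S$.

*Deleting a group.* Let $0\ne F\in I_S$, where $|S|\ge2$, and let $\rho\in S$. Regard $F$ as a Laurent polynomial in $u_\rho$. Let $F'$ be the coefficient of its lexicographically least monomial $u_\rho^\nu$. We say that $F'$ arises by *deleting $\rho$*, and we claim that $F'\in I_{S\setminus\{\rho\}}$.

We may assume that $F$ is a polynomial. Take $p\in V_{S\setminus\{\rho\}}$ and $\rho'\in S\setminus\{\rho\}$. Substitute $u_\rho=\epsilon$ and $u_{\rho'}=p_{\rho'}-\epsilon$, and give the other groups their values in $p$. The result vanishes identically in $\epsilon$, and its coefficient of $\epsilon^\nu$ is $F'(p)$. So $F'$ vanishes on the linear space $V_{S\setminus\{\rho\}}$, which proves the claim.

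*Every nonzero element of $I_S$ has at least $|S|$ terms.* This is trivial for $|S|=1$. For $|S|\ge2$, the element is not a unit, so two of its monomials differ in some group. Deleting that group removes at least one term, and induction applies.

*Reduction.* Start with the given $F$ and $S=[R]$. Delete a group whenever this removes at least $|S|/2$ terms. Each of the first $4\kappa$ deletions would remove more than $R/4$ terms, so the process stops with $|S|\ge R-4\kappa$. Up to a monomial factor, what remains is a subsum of $F$.

After dividing by a monomial, we obtain $0\ne F_1\in I_S$ in which each group occurs in fewer than $|S|/2$ terms. For $\rho,\rho'\in S$, the derivation $\partial/\partial u_{\rho a}-\partial/\partial u_{\rho'a}$ kills the generators of $I_S$, so it preserves $I_S$. It sends $F_1$ to an element with fewer than $|S|$ terms, and hence to zero.

No variable $u_{\rho a}$ can have a negative exponent in $F_1$. Otherwise, for $\rho'\ne\rho$, the derivative $\partial F_1/\partial u_{\rho a}$ would contain a lower power of it than $\partial F_1/\partial u_{\rho'a}$ does. Therefore $F_1$ is a polynomial in the sums $\sum_{\rho\in S}u_{\rho a}$.

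Distinct monomials in these sums have disjoint expansions. A monomial of degree at least two produces at least $|S|$ terms involving any given group. So $F_1$ has degree at most one. Since it vanishes on $V_S$, it equals $\ell_S(v)$ for some nonzero $v\in\Lambda$. ∎

### 4.4. Proof of Proposition 7

**Step 1: from $\mathcal L$ to an ideal.** Use §4.3 with
$$K=\mathbb Q(y),\qquad\Lambda=\operatorname{im}\mathcal L,\qquad R_1=4\kappa_1(\kappa_1+1)+1.$$
Let $\mathcal R$ be the Laurent ring over $\mathbb Q$ in $y$ and the $u_{\rho a}$, $\rho\le R_1$. Apply $\ell_{[R_1]}$ to the columns of $\mathcal L$ to obtain polynomials $Q_\alpha$, $\alpha\in\mathcal W$. Let $J\subseteq\mathcal R$ be the ideal they generate, and put $\kappa_2=R_1\kappa_1$.

If $D$ is solvable, Lemma 10 gives a nonzero element
$$G_0=\sum_\alpha H_\alpha Q_\alpha\in\varpi\mathcal R,\qquad\operatorname{wt}(G_0)\le\kappa_2,\tag{7}$$
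where each $H_\alpha$ has at most one term. It is linear in the $u_{\rho a}$.

If $D$ is not solvable, every nonzero $G\in J\cap\varpi\mathcal R$ has weight greater than $\kappa_2$. Indeed, otherwise Lemma 11 applies with $\kappa=\kappa_1$. The nonzero entries of the resulting $v$ are coefficients of $G$, so they lie in $\varpi\mathbb Q[y^{\pm1}]$. Lemma 10 then gives the contradiction
$$\operatorname{wt}(G)\ge(R_1-4\kappa_1)(\kappa_1+1)=\kappa_2+1.$$

**Step 2: detecting membership in $J$ by weight.** Let $Z=(Z_1,\dots,Z_p)$ list the variables of $\mathcal R$. Every $Q_\alpha$ is supported in $[0,\delta]^p$, where $\delta=2mE$. For an integer $N>\delta$, put
$$W=1+2|\mathcal W|N^p\bigl((N+\delta)^p-(N-\delta)^p\bigr).$$
Since $W=O(N^{2p-1})$, we can fix $N$ with $W(\kappa_2+1)\le N^{2p}$.

Let $\mathcal B=\{0,\dots,N-1\}^p$. Let $V\subseteq\mathcal R/J$ be the $\mathbb Q$-span of the $Z^{-\nu}$, $\nu\in\mathcal B$. Compute a basis of $V$ using Gröbner bases. In these coordinates, define linear forms
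$$\varphi_i(v)=\sum_{0\le l<\dim V}v_l\,i^l\qquad(1\le i\le2N^p).$$
Since $\dim V\le N^p$, at least $N^p$ of these forms are nonzero on any given nonzero $v$. Put
$$\Phi_i=\sum_{\nu\in\mathcal B}\varphi_i(Z^{-\nu})Z^\nu.$$
For $G\in\mathcal R$ and $\nu\in\mathbb Z^p$, let $G_{[\nu]}$ be the part of $G$ supported in the window $\nu-\mathcal B$. The coefficient of $Z^\nu$ in $\Phi_iG$ is
$$\varphi_i\bigl(Z^{-\nu}G_{[\nu]}\bigr).\tag{8}$$

As $\nu$ runs through a coset of $N\mathbb Z^p$, the windows partition $\mathbb Z^p$. If $G\notin J$, each of the $N^p$ cosets therefore contains some $\nu$ with $G_{[\nu]}\notin J$. Hence
$$G\notin J\quad\Longrightarrow\quad\sum_i\operatorname{wt}(\Phi_iG)\ge N^{2p}.\tag{9}$$

For $G=Q_\alpha$, the coefficient (8) vanishes unless the window meets $[0,\delta]^p$ without containing it. There are $(N+\delta)^p-(N-\delta)^p$ such windows. Thus, in the solvable case, (7) gives
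$$\sum_i\operatorname{wt}(\Phi_iG_0)\le W-1.$$

Let $U=(1,\dots,1,\Phi_1,\dots,\Phi_{2N^p})$, with $W$ initial ones. Put $\kappa_3=W(\kappa_2+1)-1$. Then:

- If $D$ is solvable, $\operatorname{wt}(G_0U)\le W\kappa_2+W-1=\kappa_3$.
- If $D$ is not solvable, $\operatorname{wt}(GU)>\kappa_3$ for every nonzero $G\in\varpi\mathcal R$. This follows from Step 1 when $G\in J$, and from (9) when $G\notin J$.

The numbers $p$, $\delta$, $N$, $W$ and $\kappa_3$ depend only on $r$ and $m$.

**Step 3: a principal ideal.** Put $t_0=\kappa_3^2(8\kappa_3+9)$. For $t\ge t_0$, let $R=\lfloor t/\kappa_3\rfloor$. Take new variables $w_{\rho a}$ and set
$$P^*=\sum_{\rho=1}^R\sum_aU_aw_{\rho a}.$$
If $D$ is solvable, then $\operatorname{wt}(P^*G_0)\le R\kappa_3\le t$.

Suppose that $D$ is not solvable and that some nonzero multiple $F$ of $\varpi P^*$ has weight at most $t\le2\kappa_3R$. Apply Lemma 11 with $K=\operatorname{Frac}\mathcal R$, $\Lambda=KU$ and $\kappa=2\kappa_3$. The resulting vector is $v=GU$ for some $G\in K^\times$. Since $U_1=1$, the element $G$ is a coefficient of $F$, so $G\in\varpi\mathcal R$. Step 2 gives
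$$\operatorname{wt}(F)\ge(R-8\kappa_3)(\kappa_3+1)\ge(R+1)\kappa_3>t,$$
a contradiction.

Finally, set $w_{1,1}=X_n$, $w_{2,1}=6$ and $w_{3,1}=2X_1$. Rescale every other $w_{\rho a}$ by six times a common denominator of the coefficients of $U$. Name the remaining variables other than $y$ as $X_2,\dots,X_{n-1}$. This gives a polynomial $P$ of the required form, and (a) holds with $G=G_0$.

Rescaling variables preserves weights. Since $P^*$ is homogeneous in the $w_{\rho a}$, any multiple of $\varpi P$ can be homogenized, using $w_{2,1}$, to a multiple of $\varpi P^*$ of the same weight. This proves (b). ∎

## 5. Reduction to one variable

Let $D$, $t$ and $P$ be as in Proposition 7. We construct $f$ such that SM($t$) has a positive answer for $f$ exactly when $D$ is solvable.

### Construction

Let $\Delta\ge1$ bound the degree of $P$ in each variable. Put
$$B=t^4\operatorname{wt}(P)^{t^2},\qquad b=2B\Delta+1,$$
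and choose a prime $M>b^n$. For $i<n$, set $\omega_i=2b^{i-1}$. The polynomial
$$C=6+2x^2+6P_1(x^M,x^{\omega_2},\dots,x^{\omega_{n-1}})$$
has the form (2), and $\operatorname{wt}(C)\le\operatorname{wt}(P)$.

Compute $d_0$ from Proposition 5. By Dirichlet's theorem, we can find a prime $d>d_0$ with
$$d\equiv1\pmod3,\qquad d\equiv2b^{n-1}\pmod M.$$
Put $\omega_n=d$. Uniqueness of balanced base-$b$ expansions gives, for $\delta\in\mathbb Z^n$,
$$\|\delta\|_\infty\le B\Delta\ \text{ and }\ \omega\cdot\delta\equiv0\pmod M\quad\Longrightarrow\quad\delta=0.\tag{10}$$

Take $\tau$ from Proposition 5, and define
$$g=\tau x^d+C,\qquad f=(x^M-1)^mg.$$
Let $\pi$ be the ring homomorphism given by
$$y\mapsto x^M,\qquad X_i\mapsto x^{\omega_i}\ \ (i<n),\qquad X_n\mapsto\tau x^d.$$
Then $\pi(P)=g$ and $\pi(\varpi P)=f$. For $(l,\delta)\in\mathbb Z\times\mathbb Z^n$, write $\Omega(l,\delta)=Ml+\omega\cdot\delta$. This is the exponent of $x$ in $\pi(y^lX^\delta)$.

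### A solution gives a sparse multiple

Take $G$ from Proposition 7(a). By (10), its distinct monomials map to distinct powers of $x$, so $\pi(G)\ne0$. Hence $\pi(PG)$ is a nonzero multiple of $f$ with at most $t$ terms.

### A sparse multiple gives a solution

Write the multiple as $gG$, where $G=\sum_\nu G_\nu x^\nu$ is nonzero and divisible by $(x^M-1)^m$. Proposition 5 gives $\operatorname{wt}(G)\le B$.

Form a graph on the support of $G$. Join $\nu$ to $\nu'$ when
$$\nu-\nu'=\Omega(l,\delta)\quad\text{for some }l\in\mathbb Z\text{ and }\|\delta\|_\infty\le\Delta.$$
By (10), this label $(l,\delta)$ is unique. The labels along any cycle sum to zero, again by (10), because a cycle has at most $B$ edges.

Choose a connected component $T$. After multiplying $G$ by a power of $x$, assume $0\in T$. Summing labels along paths gives a map $\sigma:T\to\mathbb Z\times\mathbb Z^n$ with $\Omega(\sigma(\nu))=\nu$, such that every edge has label $\sigma(\nu)-\sigma(\nu')$.

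Let $G_T$ be the part of $G$ supported on $T$. Write $\sigma_n(\nu)$ for the last coordinate of $\sigma(\nu)$, and put
$$\widetilde G=\sum_{\nu\in T}G_\nu\,\tau^{-\sigma_n(\nu)}(y,X)^{\sigma(\nu)}.$$
Then $\pi(\widetilde G)=G_T\ne0$. We check two properties.

*First, $\varpi$ divides $\widetilde G$.* Exponents congruent modulo $M$ are joined by an edge with $\delta=0$. So the part of $G$ in one residue class lies in a single component. If that component is $T$, its lift is a monomial in $X$ times a Laurent polynomial in $y$. Each residue-class part of $G$ is divisible by $(x^M-1)^m$, so each lift is divisible by $\varpi$.

*Second, $\operatorname{wt}(P\widetilde G)\le t$.* Suppose that
$$\nu+\Omega(a)=\nu'+\Omega(a'),$$
where $\nu,\nu'\in\operatorname{supp}G$ and $a,a'\in\operatorname{supp}P$. If $\nu=\nu'$, then $a=a'$ by (10). Otherwise $\nu$ and $\nu'$ are joined by an edge with label $a'-a$.

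It follows that $gG_T$ and $g(G-G_T)$ have disjoint supports. It also follows that $\sigma(\nu)+a=\sigma(\nu')+a'$ when $\nu,\nu'\in T$. Thus $\pi$ merges no distinct monomials of $P\widetilde G$, and
$$\operatorname{wt}(P\widetilde G)=\operatorname{wt}(gG_T)\le\operatorname{wt}(gG)\le t.$$

By Proposition 7(b), $D$ is solvable.

### Proof of Theorem 1

By the Davis–Putnam–Robinson–Matiyasevich theorem [M], there is a fixed integer polynomial $D(a,\xi_1,\dots,\xi_r)$ that has a zero $\xi\in\mathbb Z^r$ exactly when the Turing machine with index $a$ halts. Fix $m\ge2^{r+1}$ larger than its degree, and let $t_0=t_0(r,m)$.

For each fixed $t\ge t_0$, our construction computes from $a$ a polynomial $f$ that has a nonzero multiple with at most $t$ terms exactly when machine $a$ halts. Clearing the denominator of $g$ puts $f$ in the stated form.

Finally, the positive instances of SM($t$) are recursively enumerable, by searching over supports and using linear algebra. ∎

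## 6. Scope

Linear dependence of monomials modulo a rational polynomial is unchanged by extending scalars. Theorem 1 therefore remains true if the multiple may have coefficients in any fixed field of characteristic zero.

The constant $t_0$ can be computed from a universal Diophantine equation, but it is very large. We do not settle SM($t$) for small values such as $t=4$. The construction uses repeated cyclotomic factors and multiples of unbounded height, so it also leaves open the general squarefree case and the variant with a prescribed height bound.
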